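\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\P{\mathbb P}
\def\cH{\mathcal H}\def\cX{\mathcal X}\def\cE{\mathcal E}\def\cP{\mathcal P}
\def\cA{\mathcal A}\def\cM{\mathcal M}\def\cI{\mathcal I}\def\cL{\mathcal L}
\def\eps{\varepsilon}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\sech}{sech}\DeclareMathOperator{\dist}{dist}

\title{\bf Large deviations for the KdV equation\\ beyond the weakly nonlinear regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
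We determine the probability of strongly nonlinear extreme waves for the periodic Korteweg--de Vries equation. For Gaussian data with covariance $\eps^2K$ and exponentially decaying spectrum, the solution reaches a height $h\to\infty$ before time $T$ with probability
\[
\exp\Big(-\frac{(1+o(1))\,h^2}{2\eps^2\,(5K(0)-4\min K)}\Big),
\]
as soon as $T\gg 1/h$. The size $\eps$ need not be small. The dynamics therefore multiplies the variance in the tail by a factor between $5$ and $9$. The most likely extreme wave is a soliton on a depressed background, and it cannot be produced by dispersive focusing. For heights of order one we obtain a non-Gaussian rate function, valid at all large times, which connects this regime to the weakly nonlinear one. The main ingredient is a sharp description of the largest amplitude that KdV can reach in the small dispersion limit.
\end{abstract}

\tableofcontents

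\section{Introduction}

Dematteis, Grafke, Onorato and Vanden-Eijnden \cite{DGV,DGOV} proposed to describe rogue waves as large deviations of a nonlinear wave equation with Gaussian initial data. Their computations and experiments indicate that moderately high waves come from linear superposition, and that the highest ones are nonlinear coherent structures.

Most rigorous results concern the first of these regimes. The initial Gaussian rate function has been shown to persist for the cubic NLS equation \cite{GGKS,LW,FY} and for gravity water waves \cite{BGMS}. Berforini D'Aquino and Grande \cite{BG} proved that it persists for KdV over all polynomial timescales. They single out two possible mechanisms for this equation, dispersive focusing (the alignment of Fourier phases) and coherent structures, and show that the first one accounts for extreme waves of small height. Departures from the Gaussian rate are known for two-mode data in a beating NLS equation \cite{Gr} and, as a lower bound, for certain quasi-periodic NLS data \cite{XL}. For a truncated KdV equation they have been studied numerically \cite{QV}.

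Here we treat KdV waves whose height is not small. Normal forms at the origin give no information on such waves. We show that coherent structures take over, and we compute the rate function, the timescale and the shape of the wave.

\subsection{Main results}

On $\T=\R/2\pi\Z$ we consider
\begin{equation}\label{kdv}
u_t+u_{xxx}+uu_x=0,\qquad u(0)=\eps U,\qquad U(x)=\sum_{k\ne0}c_kg_ke^{ikx}.
\end{equation}
The $g_k$, $k\ge1$, are independent standard complex Gaussians and $g_{-k}=\overline{g_k}$. The coefficients $c_k=c_{-k}$ are positive and decay faster than any power of $k$. The covariance of $U$ is $K(x)=2\sum_{k\ge1}c_k^2\cos kx$. We set
\[
\sigma^2=K(0),\qquad K_*=\min K<0,\qquad \sigma_*^2=5\sigma^2-4K_* .
\]
The main theorem of \cite{BG} says that
\begin{equation}\label{weak}
\log\P\big(\max_xu(t,x)\ge h\big)\sim-\frac{h^2}{2\eps^2\sigma^2}
\qquad\text{for } h=\lambda\eps^{1-\delta},\quad 0<\delta<1,\quad |t|\le\eps^{-n},\quad \eps\to0 .
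\end{equation}
In particular $h\to0$. Our first two theorems concern $h\to\infty$. For these we assume that, for some $b,C>0$,
\begin{equation}\label{H}
C^{-1}e^{-bk}\le c_k\le Ce^{-k^{2/3}},\qquad k\ge1 .
\end{equation}
This covers the spectrum $c_k=e^{-b|k|}$ of \cite{GGKS,BGMS}. For $T\in(0,\infty]$, let $\cA(h,T)$ be the event that $u(t,x)\ge h$ for some $x\in\T$ and some real $t\in[0,T]$.

\begin{theorem}\label{thm:main}
Assume \eqref{H} and let $T=T(h)$. Then, uniformly in $\eps\in(0,1]$,
\begin{equation}\label{main}
\lim_{h\to\infty}\frac{\eps^2}{h^2}\log\P\big(\cA(h,T)\big)=
\begin{cases}
-1/(2\sigma_*^2)&\text{if } hT\to\infty,\\
-1/(2\sigma^2)&\text{if } hT\to0 .
\end{cases}
\end{equation}
The new rate also appears at deterministic times:
\begin{equation}\label{fixed}
\lim_{s\to\infty}\ \limsup_{h\to\infty}\ \sup_{0<\eps\le1}
\Big|\frac{\eps^2}{h^2}\log\P\big(\max_xu(s/h,x)\ge h\big)+\frac1{2\sigma_*^2}\Big|=0 .
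\end{equation}
Troughs keep the Gaussian rate for all time: $\eps^2h^{-2}\log\P(\inf_{t,x}u\le-h)\to-1/(2\sigma^2)$.
\end{theorem}

Several remarks are in order.
\begin{enumerate}
\item {\sc Regimes}: The theorem includes every $\delta>1$ in the scaling of \eqref{weak}. It also includes $\eps=1$, where it describes the tail of one fixed random solution on any fixed interval $[0,T]$.
\item {\sc Size of the effect}: We always have $5\sigma^2<\sigma_*^2\le9\sigma^2$. For $c_k=e^{-b|k|}$ the ratio $\sigma_*^2/\sigma^2$ equals $5+4\tanh b$.
\item {\sc Quasi-invariance}: Suppose that the law of $u(t)$ has a density with respect to the law of $u(0)$. By \eqref{fixed} and H\"older's inequality, these densities are unbounded in $L^{5/4}$ as $t\to0$.
\item {\sc What remains open}: The upper bound holds for all times and does not use \eqref{H}. We do not prove the matching lower bound at a single time $t\neq0$ that stays fixed as $h\to\infty$, nor for spectra outside \eqref{H}.
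\end{enumerate}

The next theorem identifies the mechanism. Let
\[
\mathcal F=\Big\{\frac{2K(\cdot-x_1)-K(\cdot-x_2)}{\sigma_*^2}\ :\ K(x_1-x_2)=K_*\Big\},\qquad
\beta=\frac{\sigma^2-2K_*}{\sigma_*^2}\in\Big(\frac15,\frac13\Big].
\]

\begin{theorem}[Soliton formation]\label{thm:soliton}
Assume \eqref{H} and $hT\to\infty$. For every $\eta>0$ there is $c>0$ such that, for large $h$ and all $\eps\in(0,1]$, the following holds with probability at least $1-e^{-ch^2/\eps^2}$ conditionally on $\cA(h,T)$. The datum satisfies $\dist_{C^2}(u(0)/h,\mathcal F)\le\eta$, and at every point $(t_*,x_*)$ with $u(t_*,x_*)\ge h$,
\begin{equation}\label{shape}
\sup_{|y|\le1/\eta}\Big|\frac1h\,u\Big(t_*,x_*+\frac y{\sqrt h}\Big)+\beta-(1+\beta)\sech^2\Big(\sqrt{\tfrac{1+\beta}{12}}\;y\Big)\Big|\le\eta .
\end{equation}
\end{theorem}

Every $f\in\mathcal F$ satisfies $\sum_k|\hat f_k|\le3\sigma^2/\sigma_*^2<3/5$. So no choice of phases for the initial Fourier modes gives a wave of height $h$, and dispersive focusing is excluded.

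The transition between the two mechanisms takes place at $\delta=1$. For a mean zero function $f$, let $\lambda_0$ be the bottom of the spectrum of $-\partial_x^2-f/6$ on $\R$, and let $\Gamma$ be the total length of its bounded gaps. Define
\[
\cM(f)=6(\Gamma-\lambda_0),\qquad
\cI(h)=\min\Big\{\sum_{k\ge1}\frac{|\hat f_k|^2}{c_k^2}\ :\ \cM(f)\ge h\Big\}.
\]

\begin{theorem}[Critical regime]\label{thm:critical}
For every $h>0$, without assuming \eqref{H},
\begin{equation}\label{crit}
\lim_{\eps\to0,\ |t|\to\infty}\eps^2\log\P\big(\max_xu(t,x)\ge h\big)=-\cI(h).
\end{equation}
No relation between $\eps$ and $t$ is required. Moreover $\cI(h)<h^2/(2\sigma^2)$ for every $h>0$, and
\[
\cI(h)\sim\frac{h^2}{2\sigma^2}\quad(h\to0),\qquad \cI(h)\sim\frac{h^2}{2\sigma_*^2}\quad(h\to\infty).
\]
\end{theorem}

\subsection{Ideas of the proof}

For a datum $Af$ with $A\to\infty$, equation \eqref{kdv} is in the small dispersion regime of Zabusky and Kruskal \cite{ZK}. The trace formula for Hill's operator shows that the solution never exceeds
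\begin{equation}\label{law}
A\,\big(2\max f-\min f+o(1)\big).
\end{equation}
Since $\sigma_*^2$ is the largest variance of $2U(x_1)-U(x_2)$, this gives the upper bound. The expression \eqref{law} agrees with the height of the leading soliton in the step problem \cite{GP}, and with the WKB analysis of the cosine datum in \cite{DBT}.

For the lower bound we must show that \eqref{law} is almost attained, in a time of order $1/A$ and at no additional Gaussian cost. About $\sqrt A$ solitons are present, so Kronecker's theorem gives no useful time. The weak limits of Lax--Levermore \cite{LL} and Venakides \cite{Ve} do not determine the height of individual peaks. We argue in two steps.

\paragraph{The local spectrum becomes thin.}
At time $s/A$ we zoom in at an arbitrary point, at the length scale $A^{-1/2}$. For large $s$, the spectrum seen from that point occupies only a small part of the range of soliton energies. To prove this we follow the mass of each Bloch wave along curves on which the Lax system grows at most polynomially. The resulting identity plays the role of the asymptotic scattering relation of Aggarwal \cite{Ag} for the Toda lattice.

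\paragraph{Commuting flows isolate the tallest soliton.}
We then use the flows generated by the diagonal Green's function, which Killip and Vi\c san \cite{KV} used to prove well-posedness. Run for a short time, they barely move the slowly varying datum. Since they commute with KdV, they also act on the oscillatory solution at time $s/A$, and there their effect is of order one. We maximize the Green's function over these flows. By Loewner's theorem, the second derivative test forces every local gap to give its largest possible contribution to the trace formula.

\subsection{Notation}

All data on $\T$ are real with mean zero, and $S_t$ is the flow of \eqref{kdv}. We write
\[
\|f\|_\cH^2=\sum_{k\ne0}|\hat f_k|^2/c_k^2,\qquad \|f\|_b=\sum_ke^{b|k|}|\hat f_k| .
\]
The space $\cH$ is the Cameron--Martin space of $U$, and $f(x)=\langle f,K(\cdot-x)\rangle_\cH$. Primes denote $x$-derivatives, except for functions of the spectral variable alone. The symbols $F[z_1,z_2]$ and $F[z_1,z_2,z_3]$ denote divided differences. A Herglotz function is a holomorphic function on the upper half plane $\C^+$ with nonnegative imaginary part.

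\section{Hill's operator and commuting flows}

\subsection{Preliminaries}

Given a solution $u$ and $A>0$, put
\begin{equation}\label{scale}
N=\sqrt{A/6},\qquad \ell=2\pi N,\qquad q(t,x)=-A^{-1}u(N^{-3}t,N^{-1}x).
\end{equation}
Then $q$ has period $\ell$ and solves $q_t=-q'''+6qq'$. If $u(0)=Af$, then $q(0,x)=v(x/N)$ with $v=-f$. The equation for $q$ is the compatibility condition of the Lax system
\begin{equation}\label{lax}
-\psi''+q\psi=z\psi,\qquad \psi_t=(2q+4z)\psi'-q'\psi .
\end{equation}
A product $g=\psi\tilde\psi$ of two solutions satisfies $g'''=4(q-z)g'+2q'g$ and
\begin{equation}\label{cons}
g_t=(2q+4z)g'-2q'g=-g'''+6qg'=\big(4\psi'\tilde\psi'+(8z-2q)g\big)' .
\end{equation}
We recall some standard spectral theory; see \cite{Te,Re,GS,MT}.

\paragraph{Bounded potentials.}
Let $\psi_\pm$ be the solutions of $-\psi''+q\psi=z\psi$ that decay at $\pm\infty$. For each $x$, the functions
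\[
m_\pm=\pm\frac{\psi_\pm'}{\psi_\pm},\qquad G=-\frac1{m_++m_-},\qquad \widetilde G=-m_+m_-G
\]
are Herglotz in $z$, and real analytic below the spectrum. The diagonal Green's function $G$ is a multiple of $\psi_+\psi_-$, and
\begin{equation}\label{Gder}
G(x;z)=\int\frac{d\nu_x(E)}{E-z},\qquad G'=(m_+-m_-)G,\qquad G''=2(q-z-m_+m_-)G .
\end{equation}
If $q_-\le q\le q_+$, then
\begin{equation}\label{comp}
\sqrt{q_--z}\le-m_\pm(x;z)\le\sqrt{q_+-z}\qquad\text{for } z<q_- .
\end{equation}
For uniformly bounded potentials these Herglotz functions therefore form normal families, and $|m_\pm|\le C/\im z$ for bounded $z$. They converge when the potentials converge weak-$*$ in $L^\infty$. The pair $m_\pm(0;\cdot)$ determines $q$, by the Borg--Marchenko theorem.

\paragraph{Periodic potentials.}
If $q$ is smooth and $\ell$-periodic, its spectrum is $[\lambda_0,\infty)$ minus the gaps $(\lambda_{2n-1},\lambda_{2n})$, whose total length we call $\Gamma$. Potentials with the same $\lambda_n$ are called isospectral, and we use the same word for the corresponding functions $u$. The KdV flow is isospectral.

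The function $\xi(x;E)=\pi^{-1}\arg G(x;E+i0)\in[0,1]$ equals $0$ below $\lambda_0$ and $1/2$ on the bands. For any $E_0\le\lambda_0$,
\begin{equation}\label{trace}
G(x;z)=\frac1{2\sqrt{E_0-z}}\exp\int_{E_0}^\infty\frac{\xi-1/2}{E-z}\,dE,\qquad
q(x)=E_0+\int_{E_0}^\infty(1-2\xi)\,dE .
\end{equation}
In particular $\lambda_0-\Gamma\le q\le\lambda_0+\Gamma$.

For $E$ inside a band, let $\phi_E$ be a Bloch solution with $\int_0^\ell|\phi_E|^2=\ell$. Let $\rho_N$ be the density of states measure. The measures of the Herglotz functions $G$ and $\widetilde G$ are $|\phi_E(x)|^2d\rho_N$ and $|\phi_E'(x)|^2d\rho_N$.

\subsection{The amplitude bound and its case of equality}

\begin{prop}\label{prop:bound}
Fix $R>0$ and let $N\to\infty$. Uniformly over smooth $v$ with $\|v\|_{C^2}\le R$, the gaps of $v(\cdot/N)$ meet $[\max v,\infty)$ in a set of measure $o(1)$. Every potential $q$ isospectral to $v(\cdot/N)$ satisfies
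\begin{equation}\label{bound}
2\min v-\max v-o(1)\le\lambda_0-\Gamma\le q\le\max v+o(1).
\end{equation}
\end{prop}

\begin{proof}
The first claim is a WKB estimate, proved in Appendix \ref{app:gaps}. It gives $\Gamma\le\max v-\lambda_0+o(1)$. Since $\lambda_0\ge\min v$, \eqref{bound} follows.
\end{proof}

From now on we write $v_-=\min v$ and $v_+=\max v$.

\begin{prop}\label{prop:rigid}
Let $v_N$ be smooth and converge in $C^2$ to a nonconstant $v$. Let $q_N$ be isospectral to $v_N(\cdot/N)$, with $\limsup q_N(0)\le2v_--v_+$. Then $q_N$ converges locally uniformly to
\[
Q(x)=v_+-2(v_+-v_-)\sech^2\big(\sqrt{v_+-v_-}\;x\big).
\]
\end{prop}

\begin{proof}
Pass to a subsequence with $q_N\to q$ weak-$*$. Let $x_N\to x$, and let $\xi$ be a weak-$*$ limit of $\xi_N(x_N;\cdot)$. By \eqref{trace} and Proposition \ref{prop:bound},
\[
q_N(x_N)\to v_+-2\int_{v_-}^{v_+}\xi\,dE,\qquad
G_q(x;z)=\frac1{2\sqrt{v_+-z}}\exp\int_{v_-}^{v_+}\frac{\xi\,dE}{E-z}.
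\]
For $x_N=0$ the hypothesis forces $\xi=1$ on $(v_-,v_+)$. Hence $G_q(\cdot;z)$ is maximal at $x=0$ for each $z<v_-$. By \eqref{Gder}, $m_+(0;z)=m_-(0;z)=(z-v_-)/\sqrt{v_+-z}$. These are the Weyl functions of $Q$, so $q=Q$. Finally, $G_Q(x;-\kappa^2)=(2\kappa)^{-1}-Q(x)/(4\kappa^3)+o(\kappa^{-3})$ as $\kappa\to\infty$. Comparing with the two formulas above gives $q_N(x_N)\to Q(x)$.
\end{proof}

\subsection{Commuting flows}\label{sec:flows}

Fix a nonconstant trigonometric polynomial $v$ and $b>0$, and put $q_0=v(\cdot/N)$. By \eqref{bound}, for large $N$ all potentials isospectral to $q_0$ are bounded by a constant $C_0=C_0(v)$. Let $\Lambda=2(C_0+\|v\|_b+1)$ and $Z=(-\Lambda-1,-\Lambda)$. For $\alpha\in Z$ consider the flow
\begin{equation}\label{flow}
\partial_\tau q=\partial_xG(x;\alpha),
\end{equation}
and let $D_\alpha$ denote differentiation along it. Given $\alpha_1,\dots,\alpha_M\in Z$ and $\tau\in\R^M$, let $\Phi_\tau$ be the composition of the corresponding flows at times $\tau_1,\dots,\tau_M$. The algebraic properties below are well known, see \cite{KV}. We give the argument because we need uniformity in $N$.

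\begin{lemma}\label{lem:flows}
The flows \eqref{flow} are globally defined on the smooth potentials isospectral to $q_0$. They are isospectral, and they commute with each other and with KdV. With $n=m_+-m_-$ and $Y=z+m_+m_-$, one has
\begin{equation}\label{D}
D_\alpha\log G(z)=-\tfrac12G(\alpha)\,n[\alpha,z],\qquad
D_\alpha n(z)=G(\alpha)\big(Y[\alpha,z]+\tfrac12n(z)\,n[\alpha,z]\big).
\end{equation}
Moreover $\Phi_\tau q_0=v_\tau(\cdot/N)$, where
\begin{equation}\label{near}
\|v_\tau-v\|_b\le CN^{-1}e^{C\|\tau\|_{\ell^1}}
\end{equation}
whenever the right side is at most $1$. The constant $C$ depends only on $v$ and $b$.
\end{lemma}

\begin{proof}
Write $\alpha=-\kappa^2$ and $k(y)=e^{-\kappa|y|}/(2\kappa)$. The resolvent series is
\[
G(x;\alpha)=\frac1{2\kappa}+\sum_{j\ge1}(-1)^j\int_{\R^j}k(y_1)k(y_1-y_2)\cdots k(y_{j-1}-y_j)k(y_j)\prod_{i=1}^jq(x+y_i)\,dy .
\]
The $j$-th kernel has $L^1$ norm at most $\kappa^{-2j-1}$. Moving $\partial_x$ onto the kernel costs a factor $2\kappa$. Hence the vector field in \eqref{flow} is Lipschitz, uniformly in $N$, on the ball of radius $\Lambda/2$ in the norms $\|q\|_{L^\infty}$ and $\|q(N\cdot)\|_b$. The same series shows that smoothness is propagated. Putting $\partial_x$ on the factors $q$ instead shows that the vector field has size $O(1/N)$ at $q_0$. Gronwall's inequality now gives \eqref{near}.

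Equation \eqref{flow} is the compatibility condition of $-\psi''+q\psi=z\psi$ with $\psi_\tau=B\psi'-\frac12B'\psi$, where $B=G(\alpha)/(2(\alpha-z))$. So the flow is isospectral. It therefore stays in $\{|q|\le C_0\}$ and is global. We also obtain
\[
D_\alpha G(z)=\frac{G(\alpha)G'(z)-G'(\alpha)G(z)}{2(\alpha-z)} .
\]
This expression is symmetric in $\alpha$ and $z$, so the flows commute. Commutation with KdV follows from $G_t=-G'''+6qG'$. Finally, \eqref{D} follows from the last display, its $x$-derivative, and \eqref{Gder}.
\end{proof}

\section{Dynamics}\label{sec:dyn}

This section shows that the bound \eqref{law} is almost attained on the timescale $1/A$.

\begin{theorem}[Maximal amplitude]\label{thm:dyn}
Let $f\neq0$ be a trigonometric polynomial and let $b,\eta>0$. There is $S$ such that for every $s\ge S$ there are functions $f_A$, defined for large $A$, for which $Af_A$ is isospectral to $Af$ and
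\[
\lim_{A\to\infty}\|f_A-f\|_b=0,\qquad
\liminf_{A\to\infty}\frac1A\max_xS_{s/A}(Af_A)\ge2\max f-\min f-\eta .
\]
\end{theorem}

We use the variables \eqref{scale} with $v=-f$. After replacing $s$ by $6s$, the time of interest is $t=Ns$, and we assume $s\ge1$. A sequence of solutions $q=q_N$, $N\to\infty$, is called \emph{admissible} if $q_N(0,x)=v_N(x/N)$ with $v_N$ smooth and $v_N\to v$ in $C^3$. Constants $C$ do not depend on $s$ or on the sequence, constants $C_s$ may depend on $s$, and $N$ is large depending on both. Admissible sequences satisfy, for all $t$,
\begin{equation}\label{apriori}
\|q(t)\|_{L^\infty}\le C_0,\qquad \|q(t)\|_{C^2}\le CN^{1/2}.
\end{equation}
The first bound is \eqref{bound}. For the second, recall that for $j=1,2,3$ KdV conserves $\int_0^\ell\big((\partial_x^jq)^2+P_j\big)dx$, where $P_j$ is a polynomial in $q,\dots,\partial_x^{j-1}q$ that is at most quadratic in the derivatives. By induction $\int_0^\ell(\partial_x^jq)^2\le CN$.

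\subsection{Transport of Bloch waves}

Let $\psi_\pm$ and $\phi_E$ evolve by \eqref{lax}, with $\psi_\pm(0,0)=1$. This preserves their Floquet multipliers and the normalization of $\phi_E$. By \eqref{cons} there are functions $X(t,x;z)$ and $\Sigma_E(t,x)$, vanishing at $(0,0)$, with
\begin{equation}\label{forms}
dX=\frac{dx+(2q+4z)\,dt}{2G},\qquad
d\Sigma_E=|\phi_E|^2dx+\big(4|\phi_E'|^2+(8E-2q)|\phi_E|^2\big)dt .
\end{equation}
Explicitly, $X=\frac12\log(\psi_-/\psi_+)$.

Let $E\le E_1:=v_++2$. The function $\Sigma_E$ increases in $x$, and $\Sigma_E(t,x+\ell)=\Sigma_E(t,x)+\ell$. Its mean over a period moves with bounded speed, because $\int_0^\ell|\phi_E'|^2\le C\ell$. Hence
\begin{equation}\label{Sig}
|\Sigma_E(t,x)-x|\le C(N+|t|).
\end{equation}
The next lemma is proved in Appendix \ref{app:X}.

\begin{lemma}\label{lem:X}
For $z\in\C^+$,
\begin{equation}\label{dzX}
\Big|\partial_zX+\int_{E\le E_1}\frac{\Sigma_E\,d\rho_N(E)}{E-z}+\mathcal R\Big|\le\frac1{\im z}.
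\end{equation}
Here $\mathcal R(t,x;\cdot)$ is holomorphic on $\C\setminus[E_1,\infty)$, real on $(-\infty,E_1)$, and $O(|x|+|t|)$ on compact sets. Moreover $\rho_N(I)\le C(|I|^{1/2}+N^{-1/4})$ for every interval $I\subset(-\infty,E_1]$.
\end{lemma}

A dyadic decomposition gives $\int_{E'\le E_1}|E'-E-ir|^{-1}d\rho_N(E')\le C(r^{-1/2}+N^{-1/4}r^{-1})$. Fix $p>0$ and integrate \eqref{dzX} in $r$. For $|t|+|x|\le C_sN$, $E\in[v_--1,v_++1]$ and $N^{-p}\le r\le1$, we get
\begin{equation}\label{equi}
N^{-1}\big|X(t,x;E+ir)-X(t,x;E+iN^{-p})\big|\le C_s\big(r^{1/2}+pN^{-1/4}\log N\big).
\end{equation}

The density $|\phi_E|^2$ can be very small where $\phi_E'$ is not, so we modify $\Sigma_E$. Put
\[
R_E^2=|\phi_E|^2+|\phi_E'|^2,\qquad \widetilde\Sigma_E=\Sigma_E+c_0\re(\overline{\phi_E}\,\phi_E').
\]
We have $|\partial_x\log R_E|\le C$ and $\int_0^\ell R_E^2\le CN$, so $R_E^2\le CN$. For a small constant $c_0>0$,
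\[
\partial_x\widetilde\Sigma_E=(1+c_0(q-E))|\phi_E|^2+c_0|\phi_E'|^2\asymp R_E^2,\qquad |\partial_t\widetilde\Sigma_E|\le N^CR_E^2,
\]
by \eqref{lax} and \eqref{apriori}. So each level set $\{\widetilde\Sigma_E=c\}$ is a curve $x=\chi_c(t)$ with speed at most $N^C$, and $\chi_{c+\ell}=\chi_c+\ell$.

\begin{lemma}[Transport]\label{lem:transport}
There are $p$ and $C$ with the following property. Let $E\le v_++1$ lie inside a band and let $z=E+iN^{-p}$. Outside an $\ell$-periodic set of levels $c$, of measure at most $1/N$ per period,
\begin{equation}\label{transport}
R_E(0,\chi_c(0))\ge N^{-C},\qquad
\big|\re X(Ns,\chi_c(Ns);z)-\re X(0,\chi_c(0);z)\big|\le C\log N .
\end{equation}
We call these levels good. Moreover $|\re X(t,x;z)-\re X(t,x';z)|\le C(|x-x'|+\log N)$.
\end{lemma}

\begin{proof}
Changing variables from $c$ to $x$ gives
\[
\int_0^\ell\!\int_0^{Ns}R_E^{-2}(t,\chi_c(t))\,dt\,dc=\int_0^{Ns}\!\!\int_0^\ell R_E^{-2}\,\partial_x\widetilde\Sigma_E\,dx\,dt\le CsN^2 .
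\]
So the time integral on the left is at most $CsN^3$, outside a set of levels of measure $1/N$. Along each curve $\log R_E$ is $N^C$-Lipschitz. Hence $N^{-C}\le R_E\le N^C$ on the whole curve, for all remaining levels.

Along such a curve, \eqref{lax} is a system $\frac d{dt}(\psi,\psi')^T=\Omega_z(t)(\psi,\psi')^T$. The matrix $\Omega_z$ is traceless, and $\|\Omega_z\|+\|\partial_z\Omega_z\|\le N^C$. Consider
\[
W=\begin{pmatrix}\phi_E&-\overline{\phi_E'}/R_E^2\\ \phi_E'&\overline{\phi_E}/R_E^2\end{pmatrix},\qquad \det W=1 .
\]
The matrix $W^{-1}(\Omega_EW-\frac d{dt}W)$ is traceless and its first column vanishes. So it is strictly upper triangular, and its norm is at most $N^C$. Therefore the propagator at energy $E$, between any two times in $[0,Ns]$, has norm at most $N^C$. By Duhamel's formula the same holds at $z=E+iN^{-p}$ if $p$ is large.

Since $|m_\pm(z)|\le CN^p$, we have $\log|\psi_\pm|=\log|(\psi_\pm,\psi_\pm')|+O(\log N)$. This proves \eqref{transport}. The last claim follows in the same way from Gronwall's inequality in $x$.
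\end{proof}

\subsection{The local spectrum}

\begin{prop}\label{prop:thin}
For every $\eta>0$ there is $S=S(v,\eta)$ with the following property. Let $s\ge S$, let $q_N$ be admissible, and let $x_N\in\R$. If $G(Ns,x_N;\cdot)$ converges to a Herglotz function with measure $\nu$, then
\[
|\supp\nu\cap(v_-,v_+)|\le\eta .
\]
\end{prop}

\begin{proof}
We may assume $x_N\in[0,\ell)$, and we pass to subsequences freely. Define
\[
\cP(z)=\frac1{2\pi}\int_\T\sqrt{v-z}\,dy,\qquad \cL(y,E)=\int_0^y\sqrt{(v-E)_+},\qquad \gamma(E)=\frac{\cL(2\pi,E)}{2\pi}=\re\cP(E+i0).
\]

\noindent{\sc Step 1: limits.}
At time zero, $1/(2G(0,Ny;z))\to\sqrt{v(y)-z}$ uniformly in $y$. Averaging $G$ over a period shows that $\rho_N$ converges to the measure $\rho$ with $\cP'(z)=-\int(E-z)^{-1}d\rho(E)$. This measure has a density $\rho'$, which is smooth and positive on $(v_-,v_+)$ away from the critical values of $v$.

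By \eqref{forms}, $N^{-1}X(Ns,x_N;\cdot)$ converges to a function $\cX$ on $\C\setminus[v_-,\infty)$. By \eqref{Sig}, the measures $N^{-1}\Sigma_E(Ns,x_N)\,d\rho_N$ converge weakly on $(-\infty,E_1]$ to $\Sigma\,d\rho$, with $|\Sigma|\le Cs$. Lemma \ref{lem:X} gives
\begin{equation}\label{rep}
\cX'(z)=-\int_{E\le E_1}\frac{\Sigma(E)\,d\rho(E)}{E-z}-\mathcal R_\infty(z).
\end{equation}
Here $\mathcal R_\infty$ is holomorphic off $[E_1,\infty)$ and real on $(-\infty,E_1)$. Both $\cX$ and $\mathcal R_\infty$ are $O(s)$ on compact subsets of their domains. In particular $|\cX'(z)|\le Cs(\im z)^{-1/2}$ near $[v_--1,v_++1]$, so $\cX$ has H\"older continuous boundary values there. By \eqref{equi},
\begin{equation}\label{lim}
\frac{\re X(Ns,x_N;E+iN^{-p})}N\to\re\cX(E),\qquad
\frac{\re X(0,Ny;E+iN^{-p})}N\to\cL(y,E),
\end{equation}
uniformly for $E$ in that interval and $y$ in bounded sets.

\smallskip\noindent{\sc Step 2: two consequences of transport.}
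We claim that
\begin{gather}
|\re\cX-\gamma\,\Sigma|\le C\quad\text{a.e. on }(v_-,v_+),\label{robin}\\
E\in\supp\nu\cap(v_-,v_+)\ \Longrightarrow\ \re\cX(E)=\cL(y,E)\ \text{ for some $y\in\R$ with } v(y)\le E .\label{level}
\end{gather}
The point of \eqref{robin} is that $C$ does not depend on $s$.

Given $E\le v_++1$ inside a band, choose a good level $c$ within distance $1$ of $\widetilde\Sigma_E(Ns,x_N)$. Then $|\chi_c(Ns)-x_N|\le\ell$. Using \eqref{Sig} at time zero and $R_E^2\le CN$, we also get $|\chi_c(0)-\Sigma_E(Ns,x_N)|\le CN$. Since $|\cL(y,E)-\gamma(E)y|\le C$, Lemma \ref{lem:transport} and \eqref{lim} give
\[
\big|\re\cX(E)-\gamma(E)N^{-1}\Sigma_E(Ns,x_N)\big|\le C .
\]
Taking weak limits proves \eqref{robin}.

Now let $E\in\supp\nu\cap(v_-,v_+)$. The measure $\nu$ is the limit of $|\phi_{E'}(Ns,x_N)|^2d\rho_N(E')$, and $\rho_N$ is locally bounded. So there are $E_N\to E$ inside bands with $|\phi_{E_N}(Ns,x_N)|^2\ge N^{-1/2}$. Then $\widetilde\Sigma_{E_N}(Ns,\cdot)$ increases by at least $N^{-1/2}/C$ on $[x_N,x_N+1]$, so some good curve $\chi_c$ ends in this interval. By \eqref{Sig} we may assume $\chi_c(0)/N\to y$. Lemma \ref{lem:transport} and \eqref{lim} give $\re\cX(E)=\cL(y,E)$.

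Suppose that $v(y)>E$. Then at time zero $(|\phi_{E_N}|^2)''\ge c_1|\phi_{E_N}|^2$ on an interval of length $c_1N$ centered at $\chi_c(0)$, for some $c_1>0$. By the maximum principle $\phi_{E_N}$ is exponentially small near $\chi_c(0)$, and hence so is $R_{E_N}$. This contradicts \eqref{transport} and proves \eqref{level}.

\smallskip\noindent{\sc Step 3: large times.}
Take any $s_j\to\infty$ and any corresponding $\nu_j,\cX_j,\Sigma_j$. Let $I\subset(v_-,v_+)$ be an open interval whose closure contains no critical value of $v$, and let $J\subset I$ be compact. Since $v$ has finitely many critical values, it suffices to show that $|\supp\nu_j\cap J|\to0$ along a subsequence.

By Step 1 we may assume that $\cX_j/s_j\to\cE$ on $\C\setminus[v_-,\infty)$, with uniform convergence of the boundary values on $I$. By \eqref{robin},
\[
\Sigma_j/s_j\to V:=\re\cE/\gamma\qquad\text{in }L^\infty(I).
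\]
The Cauchy transform is bounded on $L^2$. So \eqref{rep} shows that $\cX_j/s_j\to\cE$ strongly in $H^1_{\rm loc}(I)$, and that
\begin{equation}\label{imE}
\im\cE'=-\pi\rho'V=V\im\cP'\qquad\text{on }I .
\end{equation}

Let $y_1,\dots,y_m$ be the local minima of $v$ in $[0,2\pi)$. For $E\in I$, each component of $\{v\le E\}$ contains a point of some $y_i+2\pi\Z$, and $\cL(\cdot,E)$ is constant on it. By \eqref{level}, $\supp\nu_j\cap I$ is covered by the $m$ sets
\[
\big\{E\in I:\ (\re\cX_j(E)-\cL(y_i,E))/\gamma(E)\in2\pi\Z\big\}.
\]
The functions $\cL(y_i,\cdot)/\gamma$ are smooth on $I$. The derivative of an $H^1$ function vanishes a.e. on each of its level sets. Hence $(\re\cX_j/\gamma)'$ is bounded a.e. on $\supp\nu_j\cap J$, uniformly in $j$. Dividing by $s_j$ and using the strong convergence, we get
\[
\int_{\supp\nu_j\cap J}|V'|^2\,dE\longrightarrow0 .
\]
It remains to prove that $V'\ne0$ a.e. on $I$.

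\smallskip\noindent{\sc Step 4: nondegeneracy.}
If $V\in H^k_{\rm loc}(I)$, then \eqref{imE} gives $\cE'\in H^k_{\rm loc}(I)$, and so $V\in H^{k+1}_{\rm loc}(I)$. Thus $\cE$ is smooth up to $I$. From \eqref{imE} and $\re\cE=\gamma V$ we obtain
\[
\cE'/\cP'=V+\gamma V'/\cP'\qquad\text{on }I .
\]
Suppose that $V'=0$ on a set of positive measure. Then $V''=0$ a.e. on this set, so $(\cE'/\cP')'$ vanishes a.e. on it. By the boundary uniqueness theorem for holomorphic functions, $\cE'/\cP'$ is constant. Hence $\cE(z)=O(|z|^{1/2})$ as $z\to-\infty$. On the other hand, by \eqref{forms}, $\cE(z)$ is a limit of time averages of $(2q+4z)/(2G)$. So \eqref{comp} gives $|\cE(z)|\sim4|z|^{3/2}$, a contradiction.
\end{proof}

\subsection{Maximizing along the commuting flows}

We use Loewner's theorem \cite{Si} in the following form. Let $k$ be real and $C^1$ on an open interval. If all the matrices $(k[\alpha_i,\alpha_j])$ are positive semidefinite, then $k$ continues analytically to a Herglotz function.

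\begin{lemma}\label{lem:loewner}
Let $m$ be a Herglotz function that is real analytic on $(-\infty,v_-)$. Assume that $m<0$ and that $Y=z+m^2$ is bounded near $-\infty$. Let $\zeta<v_-$, and assume that all the matrices $(Y[\alpha_i,\alpha_j,\zeta])$ with $\alpha_i\in Z$ are positive semidefinite. Let $\nu$ be the measure of $G=-1/(2m)$ and let $a=\inf\supp\nu$. Then
\[
\xi(E)=\pi^{-1}\arg G(E+i0)\ge1/2\qquad\text{for a.e. }E>a .
\]
\end{lemma}

\begin{proof}
By Loewner's theorem $k(z)=Y[z,\zeta]$ is Herglotz. It tends to $0$ at $-\infty$, so $k(z)=\int(E-z)^{-1}d\mu(E)$ for a positive measure $\mu$ on $[v_-,\infty)$. Therefore
\[
Y[z,\bar w]=\int\frac{(E-\zeta)\,d\mu(E)}{(E-z)(E-\bar w)}
\]
is a positive kernel on $\C^+$. In particular
\begin{equation}\label{CS}
|Y[z,\bar w]|^2\le Y[z,\bar z]\,Y[w,\bar w],\qquad
0\le Y[z,\bar z]=\frac{\im Y(z)}{\im z}=1+\frac{2\re m(z)\im m(z)}{\im z}.
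\end{equation}

Let $E\in\R$ be such that $m(E+i0)$ exists and has negative real part. It suffices to show that $E\le a$. For $w=E+ir$ with $r$ small we have $Y[w,\bar w]\le1$. So $Y(E+i0)$ is real, and $d=m(E+i0)^2$ is positive. Letting $r\to0$ in \eqref{CS} gives
\begin{equation}\label{disc}
\Big|1+\frac{m(z)^2-d}{z-E}\Big|\le1\qquad\text{whenever }\re m(z)\le0 .
\end{equation}
If $\re z<E$ and $\re m(z)=0$, the fraction in \eqref{disc} has positive real part, which is impossible. By connectedness, $\re m<0$ on the whole quadrant $\{z\in\C^+:\re z<E\}$. There $0\le\im Y\le\im z$, so $m^2$ is real analytic on $(-\infty,E)$. By \eqref{disc}, $m^2\ge d>0$ on this half line. Hence $G$ is real analytic there, and $E\le a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dyn}]
Let $S$ be as in Proposition \ref{prop:thin} and let $s\ge S$. Let $q$ be the solution with datum $q_0=v(\cdot/N)$. Fix a sequence $(\alpha_i)$ dense in $Z$, and a number $\zeta\in(v_--1,v_-)$ to be chosen close to $v_-$. The mean of $G(t,\cdot;\zeta)$ is conserved, so we can choose $x_N$ with
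\begin{equation}\label{big}
G(Ns,x_N;\zeta)\ge\frac1{2\pi}\int_\T\frac{dy}{2\sqrt{v-\zeta}}-o(1).
\end{equation}
The integral diverges as $\zeta\uparrow v_-$, because $v$ is $C^2$.

Let $M=\lfloor\log\log N\rfloor$. For $\tau\in\R^M$, let $F(\tau)$ be the value of $\log G(x_N;\zeta)$ for the potential $\Phi_\tau q(Ns)$. This potential is bounded by $C_0$ and has spectrum in $[v_-,\infty)$, so $|F|\le C_\zeta$. Let $\tau_N$ maximize $F(\tau)-|\tau|^2/M$. Then $|\tau_N|^2\le2C_\zeta M$, and
\begin{equation}\label{opt}
F(\tau_N)\ge F(0),\qquad \nabla F(\tau_N)=O(M^{-1/2}),\qquad \nabla^2F(\tau_N)\le\frac2M\,\mathrm{Id}.
\end{equation}
Write $\Phi_{\tau_N}q_0=v_N(\cdot/N)$. Since $\|\tau_N\|_{\ell^1}=O(M)$, \eqref{near} gives $\|v_N-v\|_b\to0$. We set $f_A=-v_N$. The flows commute with KdV, so $\tilde q(t)=\Phi_{\tau_N}q(t)$ is the solution with this datum. It is admissible.

Take any subsequence along which $\min\tilde q(Ns)$ has a limit $q_{\min}$. We may assume that the Weyl functions of $\tilde q(Ns)$ at $x_N$ converge. We denote the limiting objects by $m_\pm,G,n,Y,\nu$.

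By \eqref{D} and the gradient condition in \eqref{opt}, $n[\alpha_i,\zeta]=0$ for all $i$. So $n$ is constant. It tends to $0$ at $-\infty$ by \eqref{comp}, and therefore $m_+=m_-=:m$. Now apply \eqref{D} twice and discard the terms containing $n$. This gives
\[
\partial_{\tau_i}\partial_{\tau_j}F(\tau_N)\longrightarrow-\tfrac12G(\alpha_i)G(\alpha_j)\,Y[\alpha_i,\alpha_j,\zeta].
\]
By the Hessian condition, the density of $(\alpha_i)$ and \eqref{comp}, Lemma \ref{lem:loewner} applies. Thus $\xi=0$ below $a=\inf\supp\nu$, and $\xi\ge1/2$ a.e. above $a$. Off $\supp\nu$ the function $G$ is real, so $\xi=1$ a.e. on $(a,\infty)\setminus\supp\nu$.

The Herglotz function $\log(2\sqrt{a-z}\,G(z))$ vanishes at $-\infty$. By \eqref{comp}, for $z$ near $-\infty$,
\[
\int_a^\infty\frac{\xi-1/2}{E-z}\,dE=\log\big(2\sqrt{a-z}\,G(z)\big)\le\frac12\log\frac{a-z}{q_{\min}-z}.
\]
Multiply by $-2z$ and let $z\to-\infty$. By Fatou's lemma and Proposition \ref{prop:thin},
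\[
a-q_{\min}\ge\int_a^\infty(2\xi-1)\,dE\ge|(a,v_+)\setminus\supp\nu|\ge v_+-a-\eta .
\]

It remains to locate $a$. The representation of $G$ gives
\[
G(\zeta)\le\Big(1+\frac{\zeta+\Lambda}{a-\zeta}\Big)G(-\Lambda)\le C\Big(1+\frac1{a-\zeta}\Big),
\]
with $C$ independent of $\zeta$. By \eqref{big} and \eqref{opt}, $G(\zeta)$ is as large as we wish if $\zeta$ was chosen close to $v_-$. We may therefore arrange $a\le v_-+\eta$. Then $q_{\min}\le2v_--v_++3\eta$. By \eqref{scale}, this is the theorem with $3\eta$ in place of $\eta$.
\end{proof}

\section{Large deviations principle}

We use two standard facts about Gaussian measures \cite{Bo}. First, as $r\to0$ the law of $rU$ satisfies a large deviations principle in $C^2$ and in $H^4$, with speed $r^{-2}$ and good rate function $\frac12\|\cdot\|_\cH^2$. Second, for $f\in\cH$ and every symmetric Borel set $B$,
\begin{equation}\label{CM}
\P(\eps U\in f+B)\ge e^{-\|f\|_\cH^2/(2\eps^2)}\,\P(\eps U\in B).
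\end{equation}

Put $\mathcal N(f)=2\max f-\min f$. Since $\|2K(\cdot-x_1)-K(\cdot-x_2)\|_\cH^2=5\sigma^2-4K(x_1-x_2)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{var}
\min\{\|f\|_\cH^2:\ \mathcal N(f)\ge1\}=\sigma_*^{-2}.
\end{equation}
The set of minimizers is exactly $\mathcal F$. Each $f\in\mathcal F$ has $\mathcal N(f)=1$ and $\min f=-\beta$. In the same way, $\min\{\|f\|_\cH^2:\max f\ge1\}=\sigma^{-2}$.

\subsection{Upper bound}\label{sec:upper}

Let $f=u(0)/h=(\eps/h)U$. Note that $\eps/h\to0$ uniformly in $\eps\le1$. For large $R$, the event $\|f\|_{H^4}>R$ has an arbitrarily large rate, so we may discard it. On its complement, \eqref{bound} with $A=h$ gives
\begin{equation}\label{ub}
\min f-o(1)\le h^{-1}u(t,x)\le\mathcal N(f)+o(1)\qquad\text{for all }t,x .
\end{equation}
The Gaussian large deviations principle and \eqref{var} yield
\[
\limsup_{h\to\infty}\ \sup_{\eps\le1}\ \frac{\eps^2}{h^2}\log\P(\cA(h,\infty))\le-\frac1{2\sigma_*^2}.
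\]
The first inequality in \eqref{ub} gives the upper bound for troughs.

Suppose now that $hT\to0$. The energy estimate $\frac d{dt}\|u\|_{H^4}\le C\|u\|_{H^4}^2$ gives $\|u(t)\|_{H^4}\le2Rh$ on $[0,T]$. The equation then gives $\|u(t)-u(0)\|_{L^\infty}\le CR^2h^2T=o(h)$. This proves the upper bound in the second case of \eqref{main}. For that case and for troughs, the matching lower bounds come from $t=0$.

\subsection{Lower bound}

Let $\eta>0$ be small. Choose a trigonometric polynomial $f$ with $\mathcal N(f)=1$ and $\|f\|_\cH^2\le\sigma_*^{-2}+\eta$. Let $S$ be given by Theorem \ref{thm:dyn}, with $b$ as in \eqref{H}. Fix $s\ge S$, and put $A=h/(1-3\eta)$ and $t=s/h$. Then $At$ is a constant larger than $S$. For large $h$ we obtain a solution $u^*$ with datum $Af_A$ such that
\[
\max_xu^*(t,x)\ge(1-2\eta)A,\qquad \|f_A\|_\cH^2\le\sigma_*^{-2}+2\eta .
\]
Here we used $\|\cdot\|_\cH\le C\|\cdot\|_b$, which follows from the lower bound in \eqref{H}.

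By \eqref{scale} and \eqref{apriori}, $\|u^*_x\|_{L^\infty}\le CA^{7/4}$. Any other solution $u$ satisfies
\[
\frac d{dt}\|u-u^*\|_{L^2}^2=-\int u_x^*\,(u-u^*)^2dx .
\]
Let $r=\exp(-C_1A^{3/4})$, with $C_1$ large depending on $s$. If $\|u(0)-Af_A\|_{L^2}\le r$, Gronwall's inequality gives $\|u(t)-u^*(t)\|_{L^2}\le A^{-1}$. Averaging over an interval of length $A^{-2}$ around the maximum of $u^*(t)$, we find $\max u(t)\ge\max u^*(t)-2\ge h$.

Next we estimate the probability of a ball of radius $r$. Require $|g_k|\le r/C$ for $k\le C\log^{3/2}(1/r)$. By the upper bound in \eqref{H} and Markov's inequality, the remaining modes have $L^2$ norm at most $r/2$ with probability at least $1/2$. Thus, for $\eps\le1$,
\[
\P(\|\eps U\|_{L^2}\le r)\ge\exp\big(-C\log^{5/2}(1/r)\big)\ge\exp(-C_sA^{15/8}).
\]
Together with \eqref{CM}, this gives
\[
\frac{\eps^2}{h^2}\log\P\big(\max_xu(s/h,x)\ge h\big)\ge-\frac{\sigma_*^{-2}+2\eta}{2(1-3\eta)^2}-C_sh^{-1/8}.
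\]
Since $\eta$ is arbitrary, \eqref{fixed} follows. If $hT\to\infty$, then $s/h\le T$ for large $h$, and the first case of \eqref{main} follows. Theorem \ref{thm:main} is proved. \qed

\subsection{Soliton formation}

We prove Theorem \ref{thm:soliton}. Given $\eta$, there is $\eta'\in(0,\eta]$ such that, for large $h$, the conditions $\dist_{C^2}(u(0)/h,\mathcal F)\le\eta'$ and $u(t_*,x_*)\ge h$ imply \eqref{shape}. Otherwise, by compactness of $\mathcal F$, there is a sequence of counterexamples with $h\to\infty$ and $u(0)/h\to f\in\mathcal F$ in $C^2$. Rescale with $A=h$ and translate $x_*$ to $0$. For $v=-f$ we have $v_+=\beta$ and $2v_--v_+=-1$. Proposition \ref{prop:rigid} then gives \eqref{shape}, a contradiction.

By \eqref{var} and the compactness of the level sets of the rate function, there are $c,\eta''>0$ such that
\[
\inf\big\{\tfrac12\|f\|_\cH^2:\ \mathcal N(f)\ge1-\eta'',\ \dist_{C^2}(f,\mathcal F)\ge\eta'\big\}\ge\frac1{2\sigma_*^2}+2c .
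\]
By the argument of Section \ref{sec:upper}, the event $\cA(h,T)\cap\{\dist_{C^2}(u(0)/h,\mathcal F)\ge\eta'\}$ has at least this rate. We divide by $\P(\cA(h,T))$ and use \eqref{main}. \qed

\subsection{The critical regime}

We prove Theorem \ref{thm:critical} using the global Birkhoff coordinates of Kappeler and P\"oschel \cite{KP}; see also \cite[Section 1]{KM}. In our normalization their result is the following. There is a real analytic diffeomorphism $\Psi$ of the mean zero subspace of $H^4$, with $\Psi(0)=0$ and $d\Psi(0)=\mathrm{Id}$, which maps isospectral sets onto the tori of fixed Fourier moduli. For $\theta\in\T^{\mathbb N}$, let $\mathrm{rot}_\theta$ multiply the $k$-th Fourier coefficient by $e^{i\theta_k}$, $k\ge1$, and put $R_\theta=\Psi^{-1}\circ\mathrm{rot}_\theta\circ\Psi$. Then
\[
S_tf=R_{t\omega(f)}f,\qquad \omega_k(f)=k^3-\frac{|\hat f_k|^2}{6k}+O(\|f\|_{H^4}^3),
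\]
and each $\omega_k$ is real analytic.

On an isospectral set, the Dirichlet eigenvalues take all positions in the closed gaps \cite{MT,KP}. So the bound $q\ge\lambda_0-\Gamma$ is attained, which means
\begin{equation}\label{Mmax}
\cM(f)=\max_\theta\,(R_\theta f)(0).
\end{equation}
The map $(\theta,f)\mapsto R_\theta f$ is continuous for the product topology, so $\cM$ is continuous. Since $\max u(t)\le\cM(\eps U)$, the upper bound in \eqref{crit} follows, uniformly in $t$.

\paragraph{Lower bound.}
Let $f_0$ be a minimizer in the definition of $\cI(h)$, and choose $\theta$ with $(R_\theta f_0)(0)\ge h$. Since $R_\theta$ is a diffeomorphism, $f\mapsto(R_\theta f)(0)$ has nonzero derivative at $f_0$ along some trigonometric polynomial. Given $\eta>0$, we perturb $f_0$ in this direction and truncate. We obtain a trigonometric polynomial $f$ with
\[
\tfrac12\|f\|_\cH^2<\cI(h)+\eta,\qquad (R_\theta f)(0)>h .
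\]
By continuity there are $n\in\mathbb N$, $r>0$ and an open $H^4$ neighborhood $O$ of $f$ such that $(S_tg)(0)>h$ whenever
\begin{equation}\label{sync}
g\in O\qquad\text{and}\qquad\dist(t\omega_k(g)-\theta_k,2\pi\Z)<r\quad\text{for }k\le n .
\end{equation}

Write $g=(a,g^\perp)$ with $a=(\re\hat g_k)_{k\le n}$, and let $\omega^{(n)}=(\omega_k)_{k\le n}$. The determinant of $\partial\omega^{(n)}/\partial a$ is analytic. By the expansion of $\omega_k$, it is nonzero at small nonzero multiples of $\sum_{k\le n}\cos kx$. Moving $f$ slightly among trigonometric polynomials of bounded degree, we may assume that it is nonzero at $f$.

By the implicit function theorem there are a ball $B$ around $\omega^{(n)}(f)$ and a neighborhood $O^\perp$ of $f^\perp$ with the following property. For each $g^\perp\in O^\perp$, the map $a\mapsto\omega^{(n)}(a,g^\perp)$ has an inverse on $B$ with Jacobian bounded below, and the resulting points $g$ are as close to $f$ as we wish. For all large $|t|$, a fixed positive fraction of the frequencies in $B$ satisfies the second condition in \eqref{sync}. So for each $g^\perp\in O^\perp$, \eqref{sync} holds for a set of nearby values of $a$ with Lebesgue measure at least $c>0$, independently of $t$.

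The two components of $\eps U$ are independent. We bound the Gaussian density of $a$ from below, and apply the large deviations lower bound to $O^\perp$. This shows that \eqref{sync} has probability at least $c\exp(-(\cI(h)+2\eta)/\eps^2)$, for small $\eps$ and all large $|t|$. Hence \eqref{crit} holds.

\paragraph{Properties of $\cI$.}
Take $f=-hK/\sigma^2$, for which $\frac12\|f\|_\cH^2=h^2/(2\sigma^2)$. The potential $-f/6$ has maximum $h/6$, so $\lambda_0+\Gamma\ge h/6$. It is nonzero and has mean zero, so $\lambda_0<0$. Hence $\cM(f)\ge h-12\lambda_0>h$. Shrinking $f$ slightly gives $\cI(h)<h^2/(2\sigma^2)$.

In particular, a minimizer $f_0$ satisfies $\|f_0\|_{H^4}\le Ch$. As $h\to0$, \eqref{Mmax} and $d\Psi(0)=\mathrm{Id}$ give
\[
h\le\sum_k|(\hat f_0)_k|+O(h^2)\le\sigma\|f_0\|_\cH+O(h^2).
\]
So $\cI(h)\sim h^2/(2\sigma^2)$. As $h\to\infty$, \eqref{bound} and \eqref{var} give $h\le\mathcal N(f_0)+o(h)\le\sigma_*\|f_0\|_\cH+o(h)$. Conversely, Theorem \ref{thm:dyn} gives $\cM(Af)\ge A(\mathcal N(f)-o(1))$ for every trigonometric polynomial $f\neq0$. By \eqref{var}, $\cI(h)\sim h^2/(2\sigma_*^2)$. \qed

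\appendix
\section{Technical results}

\subsection{Gaps above the potential}\label{app:gaps}

We prove the first claim of Proposition \ref{prop:bound}. Let $q=v(\cdot/N)$, fix $\eta>0$, and let $E\ge v_++\eta$. Constants may depend on $R$ and $\eta$. Put $k=\sqrt{E-q}$. The Pr\"ufer angle of a real solution, defined by $\tan\theta=k\psi/\psi'$, satisfies $\theta'=k+\frac{k'}{2k}\sin2\theta$. If $E$ lies in a gap, there is a real Floquet solution, and $\theta(\ell)-\theta(0)\in\pi\Z$ for it. Writing $1=\theta'/k-\frac{k'}{2k^2}\sin2\theta$ and integrating by parts, we get
\[
\int_0^\ell\frac{k'}{2k}\sin2\theta\,dx=\int_0^\ell\Big[\Big(\frac{k'}{4k^2}\Big)'\cos2\theta-\frac{k'^2}{4k^3}\sin^22\theta\Big]dx=O\big(N^{-1}(E-v_+)^{-3/2}\big).
\]
So $\Theta(E)=\int_0^\ell k\,dx$ lies within this distance of $\pi\Z$.

On the block $2^j\eta\le E-v_+\le2^{j+1}\eta$ we have $\Theta'\asymp N2^{-j/2}$. At most $CN2^{j/2}$ multiples of $\pi$ are relevant, and each one accounts for a set of energies of measure at most $CN^{-2}2^{-j}$. Summing over $j\ge0$, the gaps above $v_++\eta$ have total length $O(1/N)$. Since $\eta$ is arbitrary, the claim follows.

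\subsection{Proof of Lemma \ref{lem:X}}\label{app:X}

Let a dot denote $\partial_z$. We have $\dot m_+=\psi_+^{-2}\int_x^\infty\psi_+^2$ and $\dot m_-=\psi_-^{-2}\int_{-\infty}^x\psi_-^2$. Hence $G\dot m_\pm$ is a constant multiple of $e^{\pm2X}$ times the corresponding integral. By \eqref{forms}, and \eqref{cons} applied to $\psi_\pm^2$,
\[
\partial_x(G\dot m_\pm)=\pm(\dot m_\pm-G),\qquad
\partial_t(G\dot m_\pm)=\pm\big((2q+4z)\dot m_\pm-G(4m_\pm^2+8z-2q)\big).
\]
Let $\mathcal B=\frac12G(\dot m_--\dot m_+)$. Using $m_++m_-=-1/G$, we obtain
\[
d(\partial_zX-\mathcal B)=-G\,dx-\big(4\widetilde G+(8z-2q)G\big)\,dt .
\]
Since $|\dot m_\pm|\le\im m_\pm/\im z$, we have $|\mathcal B|\le1/(2\im z)$.

Subtract from $G$ and $\widetilde G$ the Cauchy transforms of their measures restricted to $(-\infty,E_1]$. By \eqref{comp}, the restricted measures have bounded mass, and the remainders are uniformly bounded on compact subsets of $\C\setminus[E_1,\infty)$. Writing $8z=8E-8(E-z)$, the right side above becomes
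\[
-\int_{E\le E_1}\frac{d\Sigma_E}{E-z}\,d\rho_N(E)
\]
plus a closed form whose coefficients are bounded on such compact sets and real for $z<E_1$. Integrating from $(0,0)$ to $(t,x)$ gives \eqref{dzX}.

Finally, apply Dirichlet--Neumann bracketing at time zero on intervals of length $N^{1/2}$. On each of them $q$ oscillates by $O(N^{-1/2})$. For $E\le E_1$ this gives
\[
\rho_N((-\infty,E])=\frac1{2\pi^2}\int_\T\sqrt{(E-v_N)_+}\,dy+O(N^{-1/4}).
\]
The main term is $\frac12$-H\"older in $E$, which proves the bound on $\rho_N(I)$. \qed

\end{document}
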